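\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Order by disorder and the $11/12$ law for the classical\\ kagome Heisenberg antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the classical Heisenberg antiferromagnet on the kagome lattice at low temperature $T$. Its ground states form a singular set whose dimension is proportional to the volume. Chalker, Holdsworth and Shender predicted in 1992 that thermal fluctuations select the coplanar ground states, and that the energy per spin is asymptotic to $\frac{11}{12}T$ rather than to $T$. We prove both statements in infinite volume, for every translation invariant Gibbs state. On regions whose size is a small power of $1/T$, the distance to the coplanar states is $T^{1/4}$, up to an arbitrarily small error in the exponent.
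\end{abstract}

\section{Introduction}

At low temperature a Gibbs measure concentrates near the minimizers of the energy. If the minimizers are not all related by symmetries, fluctuations may favour some of them. This effect is called order by disorder. The Heisenberg antiferromagnet on the kagome lattice is its standard example among highly frustrated magnets. There the favoured states are singular points of the set of minimizers, and a Gaussian approximation is not available.

\bigskip
\noindent\emph{1. Setup and first main result}
\medskip

Let $\TT$ be the tiling of the plane by equilateral triangles of side one. The midpoints of its edges form the kagome lattice, two midpoints being neighbours if their edges lie in a common triangle. We therefore attach a spin $S_e\in\mathbb S^2\subset\RR^3$ to each edge $e$ of $\TT$. For a triangle $t$ and a finite union $\Lambda$ of triangles, set
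\[
 L_t=\sum_{e\subset t}S_e,\qquad H_\Lambda=\frac12\sum_{t\subset\Lambda}|L_t|^2 .
\]
Up to a constant, $H_\Lambda$ is the sum of $S_e\cdot S_{e'}$ over neighbouring sites. For an event $E$ write
\[
 Z_\Lambda(\beta;E)=\int_E\exp(-\beta H_\Lambda)\prod_{e\subset\Lambda}\mathrm dS_e ,
\]
where $\mathrm dS_e$ is the uniform probability measure and boundary edges are included. We omit $E$ when it is the whole space.

Let $\Lambda_n$ be a lattice rhombus of side $n$ with a corner at the origin. It has $2n^2$ triangles and $3n^2+O(n)$ edges. Let $\cG_\beta$ be the set of translation invariant Gibbs states at inverse temperature $\beta$. It contains all limit points of the measures with periodic boundary conditions. The pressure per spin, and the energy per spin of $\mu\in\cG_\beta$, are
\[
 \psi(\beta)=\lim_{n\to\infty}\frac{\log Z_{\Lambda_n}(\beta)}{3n^2},\qquad
 u(\mu)=\lim_{n\to\infty}\frac{\mu(H_{\Lambda_n})}{3n^2}.
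\]

\begin{thm}\label{T1}
There are constants $s_*\in\RR$ and $c_*>0$ such that, as $\beta\to\infty$ and uniformly in $\mu\in\cG_\beta$,
\[
 \psi(\beta)=-\frac{11}{12}\log\beta+s_*+O(\beta^{-c_*}),\qquad
 u(\mu)=\frac{11}{12\beta}+O(\beta^{-1-c_*}).
\]
\end{thm}

Write $u(T)$ for the energy of any state at temperature $T=1/\beta$. The theorem gives
\[
 \frac{u(T+hT)-u(T)}{hT}\longrightarrow\frac{11}{12}\qquad(T\downarrow0),
\]
uniformly for $T^{c_*/2}\le h\le1$. In this sense the specific heat tends to $11/12$. We do not claim that $u$ is differentiable at each temperature. Our value $c_*=1/6000$ is not optimized.

\bigskip
\noindent\emph{2. Mode counting and second main result}
\medskip

A configuration is a ground state if $L_t=0$ for all $t$. It is \emph{coplanar} if all spins lie in one plane through the origin. A coplanar ground state uses three directions at mutual angles $2\pi/3$, each once on every triangle.

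There are many other ground states. Colour the vertices of $\TT$ properly with three such directions, and give each edge the colour missing at its endpoints. The six spins on the edges meeting at a vertex can then be rotated around the colour of that vertex at no cost in energy. This can be done independently at one third of the vertices.

The value $11/12$ comes from the following count \cite{CHS92}. For each vertex of $\TT$ there are three spins, hence six degrees of freedom. At a coplanar ground state the Hessian of the energy has rank five per vertex. The remaining mode enters the energy at fourth order. A quadratic mode carries energy $T/2$. A quartic mode carries $T/4$ and has amplitude $T^{1/4}$. This gives $\frac13(\frac52+\frac14)T=\frac{11}{12}T$ per spin. It also suggests that the coplanar states dominate, since soft modes increase the available volume.

The count is not a proof. The quartic energy is not coercive, as the rotations above show. Other singular ground states might carry more weight. Finally, the volume tends to infinity before the temperature tends to zero.

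Let $\Delta_\ell$ be a lattice triangle of side $\ell$ with a corner at the origin, and let $M_\ell$ be the set of coplanar ground states on $\Delta_\ell$. Put
\[
 \dist(S,M_\ell)=\inf_{S'\in M_\ell}\ \max_{e\subset\Delta_\ell}|S_e-S'_e| .
\]

\begin{thm}\label{T2}
Let $0<\eta<\frac14$ and $\ell=\lceil\beta^{\eta/100}\rceil$. There is $\beta_0(\eta)$ such that for all $\beta\ge\beta_0(\eta)$ and $\mu\in\cG_\beta$,
\[
 \mu\Bigl(\beta^{-1/4-\eta}\le\dist(S,M_\ell)\le\beta^{-1/4+\eta}\Bigr)\ge1-\beta^{-\eta/100}.
\]
In particular every zero temperature limit of such states is supported on coplanar ground states.
\end{thm}

The plane in Theorem \ref{T2} is random and depends on the region, so the result is compatible with the Mermin--Wagner theorem.

\bigskip
\noindent\emph{3. Motivation and related works}
\medskip

The notion of order by disorder goes back to Villain, Bidaux, Carton and Conte \cite{VBCC80}. Coplanar selection and the value $11/12$ were predicted by Chalker, Holdsworth and Shender \cite{CHS92}. They have since been examined by expansions and simulations; see \cite{HR92,RB93,MC98,Zh08}. The description by spins on the edges of $\TT$ is the ``spin origami'' picture of \cite{SCHB93}. We are not aware of an earlier proof of either prediction, even for the coefficient of $\log\beta$ in the pressure. Which coplanar states are preferred is a finer question \cite{HR92,CM13}, and we do not address it.

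The closest rigorous results are those of Biskup, Chayes and Kivelson \cite{BCK04} and of Biskup, Chayes and Nussinov \cite{BCN05}. They prove order by disorder for continuous spins by combining chessboard estimates with a spin wave approximation. In their models the ground states have a bounded number of continuous parameters, and Gaussian fluctuations decide the selection. Neither feature is present here.

Our strategy comes from Weber's study \cite{We10} of the invariant measure of the stochastic Allen--Cahn equation; see \cite{OWW14,SSS25} for later work in that setting. He bounds the normalization constant from below by integrating over a tube around the manifold of minimizers, and compares this with the weight of the complement of the tube. He does so on a domain that grows like a power of the inverse temperature. We follow this scheme with the coplanar states as the manifold. On a domain of size $\beta^\gamma$ with small $\gamma$, the expansion in tubular coordinates is still accurate, while boundary effects are already negligible. Both properties are needed for Theorem \ref{T1}.

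In \cite{We10} the complement of the tube has higher energy. Here it contains ground states, so we must show that it has small volume. This is Proposition \ref{P:vol}, the main estimate of the paper. We turn it into a local statement by a chessboard estimate. Such estimates are due to Fr\"ohlich, Lieb, Israel and Simon \cite{FL78,FILS78}, and have been applied to general translation invariant states in \cite{BK06,HP22}. The usual proof needs a torus that is reflection positive in all the directions used. We need the three directions of $\TT$, and give a separate argument for this case.

\bigskip
\noindent\emph{4. Structure of the paper}
\medskip

Section \ref{S2} introduces tubular coordinates and describes the energy near the coplanar states. Section \ref{S3} contains the lower bounds on the pressure and the volume estimate. In Section \ref{S4} we prove the chessboard estimate and Theorem \ref{T2}. Theorem \ref{T1} follows in Section \ref{S5}.

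The letters $C$ and $c$, and the constants implied by $O(\cdot)$, stand for absolute positive constants unless a dependence is indicated. The parameters $\eps$ and $\rho$ are always smaller than a suitable absolute constant, and $\beta$ is larger than one.

\section{The energy landscape}\label{S2}

This section is deterministic. We introduce coordinates near the coplanar states and give a local criterion for a configuration to lie in a tube around them. We then show that the energy has an approximate scaling symmetry in this tube.

Write
\[
 S_e=\bigl(\sqrt{1-z_e^2}\cos\alpha_e,\ \sqrt{1-z_e^2}\sin\alpha_e,\ z_e\bigr),
 \qquad \mathrm dS_e=\frac{\mathrm d\alpha_e\,\mathrm dz_e}{4\pi}.
\]
A \emph{colouring} is a choice of $\theta_e\in\{0,\frac{2\pi}3,\frac{4\pi}3\}$ in which each triangle has all three values. The coplanar ground states are the rotations of the configurations $\alpha=\theta$, $z=0$. Given a colouring, put $\varphi=\alpha-\theta$. We call $(\varphi,z)$ tubular coordinates.

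Let $\nu_e=(\cos\theta_e,\sin\theta_e)$, $\nu_e^\perp=(-\sin\theta_e,\cos\theta_e)$ and $(Az)_t=\sum_{e\subset t}z_e$. If $|z_e|\le C\rho$ and $|\varphi_e|\le C\rho^2$ on $t$, then $\sum_{e\subset t}\nu_e=0$ gives
\begin{equation}\label{exp}
 L_t=\Bigl(\ \sum_{e\subset t}\bigl(\varphi_e\nu_e^\perp-\tfrac12z_e^2\nu_e\bigr)+O(\rho^4),\ \ (Az)_t\Bigr)\in\RR^2\times\RR .
\end{equation}
The \emph{tube} $U_\ell(\rho)$ is the set of configurations on $\Delta_\ell$ such that, for some colouring,
\[
 |z_e|\le\rho,\qquad|\varphi_e|\le\rho^2,\qquad|L_t|\le\rho^2\qquad\text{for all }e,t\subset\Delta_\ell .
\]
The region $\Delta_\ell$ has $\ell^2$ triangles and $N=\frac32\ell(\ell+1)$ edges. The soft modes form the kernel of $A:\RR^N\to\RR^{\ell^2}$. Let $\Pi$ be the orthogonal projection onto this kernel.

\begin{lem}\label{L:lin}
The map $A$ is onto, and $\|z-\Pi z\|_\infty\le C\ell^3\|Az\|_\infty$.
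\end{lem}

\begin{proof}
Leave $\Delta_\ell$ from a triangle $t$ along a self-avoiding chain of adjacent triangles. Put the values $1,-1,1,\dots$ on the edges crossed. The resulting vector is mapped by $A$ to the indicator of $t$. So $A$ is onto, and there is $y$ with $Ay=Az$ and $\|y\|_\infty\le\ell^2\|Az\|_\infty$. The vector $z-\Pi z=y-\Pi y$ has Euclidean norm at most $\|y\|_2\le C\ell\|y\|_\infty$.
\end{proof}

Let $e=vw$ be an edge with adjacent triangles $vwx$ and $vwy$. Define
\begin{equation}\label{dD}
 d_e=\max_{o\in\{v,w\}}|S_{ox}-S_{oy}|,\qquad
 D_e=\min_{o\in\{v,w\}}|\det(S_e,S_{ox},S_{oy})| .
\end{equation}
Thus $D_e$ measures how far the two triangles are from being coplanar. Note that $D_e\le d_e$. If $|L_t|\le\eps$ on both triangles, the two distances in the definition of $d_e$ differ by at most $2\eps$.

\begin{lem}\label{L:rig}
Suppose that $|L_t|\le\eps$ for all $t\subset\Delta_\ell$.
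\begin{enumerate}
\item[(i)] If $\kappa\ge\eps$ and $D_e\le\kappa$ for all interior edges, then after a rotation $|z_e|\le C\ell\kappa$ for all $e$.
\item[(ii)] If $|z_e|\le r$ for all $e$ and $\ell(\eps+r^2)\le c$, then after a rotation about the vertical axis there is a colouring with $|\varphi_e|\le C\ell(\eps+r^2)$ for all $e$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Two spins of one triangle have scalar product $-\frac12+O(\eps)$. Their cross product has length $\frac{\sqrt3}2+O(\eps)$. Up to an angle $O(\eps)$, the line it spans does not depend on the pair chosen. Call it the normal of the triangle. The identity
\[
 (m\times p)\times(m\times q)=\det(m,p,q)\,m
\]
shows that the normals of adjacent triangles make an angle at most $C\kappa$. Any two triangles of $\Delta_\ell$ are joined by a chain of length at most $C\ell$. It remains to rotate one normal to the vertical.

(ii) On each triangle the unit vectors $(\cos\alpha_e,\sin\alpha_e)$ sum to $O(\eps+r^2)$. Their mutual angles are therefore $2\pi/3+O(\eps+r^2)$. Rotate so that one $\alpha_e$ vanishes. Following chains of triangles, we find that every $\alpha_e$ is within $C\ell(\eps+r^2)$ of a multiple of $2\pi/3$. These multiples form a colouring.
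\end{proof}

The next lemma is the rigorous form of the mode count.

\begin{lem}\label{L:scal}
If $\ell^3\rho\le1$ and $\beta/2\le\beta'\le2\beta$, then
\[
 \log Z_{\Delta_\ell}(\beta')\ge\log Z_{\Delta_\ell}\bigl(\beta;U_\ell(\rho)\bigr)+\frac{11}8\ell^2\log\frac\beta{\beta'}-C\ell-C\beta\ell^5\rho^5 .
\]
\end{lem}

\begin{proof}
Put $\lambda=(\beta/\beta')^{1/2}$. On $U_\ell(\rho)$ keep the colouring and change variables by
\[
 \varphi'=\lambda\varphi,\qquad z'=\lambda^{1/2}\,\Pi z+\lambda\,(z-\Pi z).
\]
Then $Az'=\lambda Az$. Since $\|Az\|_\infty\le\rho^2$, Lemma \ref{L:lin} gives $z'_e=\lambda^{1/2}z_e+O(\ell^3\rho^2)$. In particular $|z'_e|\le C\rho$ and $(z'_e)^2=\lambda z_e^2+O(\ell^3\rho^3)$. By \eqref{exp}, $L'_t=\lambda L_t+O(\ell^3\rho^3)$. As $|L_t|\le\rho^2$, we obtain
\[
 \beta'|L'_t|^2=\beta|L_t|^2+O(\beta\ell^3\rho^5).
\]
Different colourings have disjoint images, because $|\varphi'_e|<\pi/3$. The map is thus injective. By Lemma \ref{L:lin} the kernel of $A$ has dimension $N-\ell^2$, so the Jacobian is
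\[
 \lambda^{N}\,\lambda^{(N-\ell^2)/2}\,\lambda^{\ell^2}=\lambda^{11\ell^2/4+O(\ell)} .
\]
Restricting the integral $Z_{\Delta_\ell}(\beta')$ to the image gives the claim.
\end{proof}

\section{Volume estimates}\label{S3}

We first bound the pressure from below in two ways. Then we bound from above the volume of the set of approximate ground states, with a gain for each edge at which coplanarity fails.

\begin{prop}\label{P:low}
For large $\beta$ we have $-\frac{11}{12}\log\beta-C\le\psi(\beta)\le0$.
\end{prop}

\begin{proof}
The upper bound holds because $H\ge0$. Put $\delta=\beta^{-1/2}$, colour the edges of $\Lambda_n$ according to their direction, and let $N_n$ be their number. By \eqref{exp}, $\beta|L_t|^2\le C$ on the set
\begin{equation}\label{tube}
 \|\varphi\|_\infty\le\delta,\qquad\|z\|_\infty\le2\sqrt\delta,\qquad\|Az\|_\infty\le\delta .
\end{equation}
The image of the cube $[-\sqrt\delta,\sqrt\delta]^{N_n}$ under $A$ is covered by $(7/\sqrt\delta)^{2n^2}$ cubes of side $\delta$. One of their preimages $X$ in the original cube has volume at least $(2\sqrt\delta)^{N_n}(\sqrt\delta/7)^{2n^2}$. For $z^0\in X$, every $z\in X-z^0$ satisfies the last two conditions in \eqref{tube}. Therefore
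\[
 Z_{\Lambda_n}(\beta)\ge c^{\,n^2}\,\delta^{\frac32N_n+n^2}.
\]
The exponent of $\delta$ is $\frac{11}2n^2+O(n)$, and the claim follows.
\end{proof}

\begin{lem}\label{L:glue}
For large $\beta$ and all $\ell\ge1$ we have $\frac32\ell^2\psi(\beta)\ge\log Z_{\Delta_\ell}(\beta)-C\ell\log\beta$.
\end{lem}

\begin{proof}
Let $Y(\xi)$ be the integral of $\exp(-\beta H_{\Delta_\ell})$ over the interior spins when the $3\ell$ boundary spins equal $\xi$. Choose $\xi^*$ with $Y(\xi^*)\ge Z_{\Delta_\ell}(\beta)$. If each boundary spin is moved by at most $1/\beta$, then $\log Y$ changes by at most $C\ell$.

The reflections in the lines of the tiling $\ell\TT$ preserve the model, and they generate a group with fundamental domain $\Delta_\ell$. They extend $\xi^*$ consistently to all edges on these lines. In a large rhombus, restrict the spins on these edges to caps of radius $1/\beta$ around the values so obtained. Each cap has measure at least $c\beta^{-2}$. Given these spins, the integral factorizes over the triangles of $\ell\TT$. Each of them contributes at least $\exp(-C\ell)\,Y(\xi^*)$ and accounts for $\frac32\ell^2$ spins.
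\end{proof}

The upper bound rests on three elementary estimates on the sphere.

\begin{lem}\label{L:area}
For $p,q\in\mathbb S^2$ let $\Gamma=\{m\in\mathbb S^2:\ |m\cdot p+\frac12|\le2\eps,\ |m\cdot q+\frac12|\le2\eps\}$.
\begin{enumerate}
\item[(i)] The part of $\Gamma$ where $|\det(m,p,q)|\ge D$ has area at most $C\eps^2/D$.
\item[(ii)] The set $\Gamma$ has area at most $C\eps^{3/2}+C\eps^2/\max(|p-q|,\eps)$.
\item[(iii)] The part of $\Gamma$ in a ball of radius $r\ge\eps$ has area at most $C\eps r$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $m\mapsto(m\cdot p,m\cdot q)$ has Jacobian $|\det(m,p,q)|$. It is at most two-to-one when $p,q$ are linearly independent. So (i) follows from the area formula.

Next use the coordinate $s=m\cdot p$ and the angle $\alpha$ around $p$. On $\Gamma$, $s$ lies in an interval of length $4\eps$ around $-\frac12$. In a ball of radius $r$ the angle then ranges over a set of measure at most $Cr$. This proves (iii), and also (ii) when $d:=|p-q|\le\eps$.

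Let $d>\eps$. If $\Gamma$ is not empty then $|p+q|\ge\frac12$, so $|p\times q|=\frac12d\,|p+q|\ge d/4$. With a suitable origin for $\alpha$,
\[
 m\cdot(q-p)=-\tfrac12sd^2+\sqrt{1-s^2}\,|p\times q|\cos\alpha ,
\]
and on $\Gamma$ this lies in $[-4\eps,4\eps]$. For fixed $s$, therefore, $\cos\alpha$ lies in an interval of length $C\eps/d$ whose centre has modulus at most $Cd$. If $d\le c$, the centre lies in $[-\frac12,\frac12]$ and the admissible angles have measure at most $C\eps/d$. If $d>c$, they have measure at most $C\sqrt\eps$.
\end{proof}

To each interior edge of $\Lambda_n$ we attach two integer \emph{labels},
\[
 f_e=\max\Bigl\{0,\Bigl\lfloor\log_2\frac{\sqrt\eps}{\max(d_e,\eps)}\Bigr\rfloor\Bigr\},\qquad
 g_e=\max\Bigl\{0,\Bigl\lfloor\log_2\frac{D_e}{\sqrt\eps}\Bigr\rfloor\Bigr\}.
\]
Both lie between $0$ and $|\log\eps|$. A large $g_e$ signals a failure of coplanarity. A large $f_e$ signals that two spins almost coincide, which allows rotations of the kind described in the introduction.

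\begin{prop}\label{P:vol}
For $G\ge0$ let $X_n$ be the set of configurations on $\Lambda_n$ with $|L_t|\le\eps$ for all $t$ and $\sum_eg_e\ge Gn^2$. Its measure under $\prod\mathrm dS_e$ satisfies
\[
 \limsup_{n\to\infty}|X_n|^{1/n^2}\le C\,\eps^{11/2}\,|\log\eps|^6\,2^{-G/15}.
\]
\end{prop}

\begin{proof}
There are at most $(C|\log\eps|)^{6n^2+O(n)}$ assignments of labels. Fix one with $\sum_eg_e\ge Gn^2$, and let $X$ be the corresponding part of $X_n$. We bound $|X|$ by integrating out the spins in one of twelve possible orders, and then show that at least one order gives the desired gain.

A \emph{flag} is an ordered triple $(v,w,x)$ of the vertices of a triangle. Its \emph{type} is the pair $(w-v,x-v)$. There are twelve types, and each vertex $v$ begins one flag of each type. Sums over flags run over those with $v\in\Lambda_n$ at distance at least $5$ from the boundary. Put $x'=x+v-w$, so that the edge $xx'$ is a translate of $wv$. Write $f^*_e=f_e$ if $f_e>0$ and $f^*_e=-\infty$ otherwise. Define
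\[
 \chi(v,w,x)=\max\{g_{vw}-f_{vw},\ f^*_{wx},\ f^*_{xx'}\}.
\]

\emph{Step 1: for each type,}
\begin{equation}\label{seq}
 |X|\le\prod_{\text{flags of this type}}C\eps^{11/2}\,2^{-\chi(v,w,x)} .
\end{equation}
The vectors $u_1=x-w$ and $u_2=v-x$ depend only on the type and form a lattice basis. Order the vertices by their $u_2$-coordinate, breaking ties by the $u_1$-coordinate. Reveal each spin when the later endpoint of its edge is reached. By Fubini's theorem it suffices to bound the measure of the admissible spins at each step, uniformly in the earlier spins. Near the boundary we use the bound $1$.

The earlier neighbours of $v$ are $w=v-u_1-u_2$, $x=v-u_2$ and $y=v-u_1$. The new spins are $m=S_{vw}$, $S_{vx}$ and $S_{vy}$. The spins $p=S_{wx}$ and $q=S_{wy}$ are already known. The triangles $vwx$ and $vwy$ impose
\begin{equation}\label{bow}
 |S_{vx}+m+p|\le\eps,\qquad|S_{vy}+m+q|\le\eps .
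\end{equation}
Hence $m$ belongs to the set $\Gamma$ of Lemma \ref{L:area}. Given $m$, the other two new spins range over a set of measure at most $C\eps^4$. It remains to confine $m$ to an area $C\eps^{3/2}2^{-\chi}$. We treat the three entries of the maximum separately.

If $g_{vw}>0$, then $|\det(m,p,q)|\ge2^{g_{vw}}\sqrt\eps$, and we apply Lemma \ref{L:area}(i). If $g_{vw}=0$, we use
\[
 \max(|p-q|,\eps)\ge\tfrac13\max(d_{vw},\eps)\ge\tfrac16\,2^{-f_{vw}}\sqrt\eps
\]
and Lemma \ref{L:area}(ii). In both cases the area is at most $C\eps^{3/2}2^{f_{vw}-g_{vw}}$.

Now let $e$ be $wx$ or $xx'$, and suppose $f_e>0$. One of the two triangles at $e$ has apex $v$. The other has apex $a=x-u_1-u_2$ if $e=wx$, and $a=x+u_1$ if $e=xx'$. In both cases $a$ precedes $v$, so $S_{xa}$ is already known. By \eqref{dD}, $|S_{vx}-S_{xa}|\le r:=2^{-f_e}\sqrt\eps$, and $r\ge\eps$. By \eqref{bow}, $m$ lies within $2r$ of the known point $-p-S_{xa}$. Lemma \ref{L:area}(iii) bounds the area by $C\eps^{3/2}2^{-f_e}$. This proves \eqref{seq}.

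\emph{Step 2: a local inequality.} The exponent $\chi$ can be negative. We correct it by a term that telescopes:
\[
 \sigma(v,w,x)=\chi(v,w,x)+f_{vw}-f_{xx'} .
\]
We claim that
\begin{equation}\label{slack}
 \sigma(v,w,x)\ge\max\bigl\{0,\ \ g_{vw}-f_{xx'},\ \ f_{wx}-f_{xx'},\ \ \min(f_{vw},f_{wx})\bigr\}.
\end{equation}
The second bound is immediate, and it gives $\sigma\ge0$ if $f_{xx'}=0$. If $f_{xx'}>0$, then $\chi\ge f_{xx'}$, so again $\sigma\ge0$. If $f_{wx}=0$, the last two bounds follow from the first. If $f_{wx}>0$, they follow from $\chi\ge\max(f_{wx},f_{xx'})$.

The triple $(v,x',x)$ is also a flag, and $x+v-x'=w$. The third bound in \eqref{slack} for this flag reads $\sigma(v,x',x)\ge f_{xx'}-f_{wx}$. Adding the second bound for $(v,w,x)$ gives
\[
 g_{vw}\le\sigma(v,w,x)+\sigma(v,x',x)+f_{wx}.
\]
Exchanging $v$ and $w$, and writing $x''=x+w-v$, we also get
\[
 g_{vw}\le\sigma(w,v,x)+\sigma(w,x'',x)+f_{vx}.
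\]
The last bound in \eqref{slack} gives $\min(f_{vx},f_{wx})\le\sigma(v,x,w)$. Since $\sigma\ge0$, we conclude that
\begin{equation}\label{five}
 g_{vw}\le\sigma(v,w,x)+\sigma(v,x',x)+\sigma(w,v,x)+\sigma(w,x'',x)+\sigma(v,x,w).
\end{equation}

\emph{Step 3: summation.} Each of the five triples in \eqref{five} is the image of $(v,w,x)$ under a bijection of the set of all flags. Each edge occurs as $vw$ in four flags. Summing, we obtain
\[
 4\sum_eg_e\le5\sum_{\rm flags}\sigma+O(n|\log\eps|).
\]
So for one of the twelve types, the sum of $\sigma$ is at least $Gn^2/15-O(n|\log\eps|)$. For a fixed type, $xx'$ is the translate of $wv$ by the fixed vector $u_1$. The sums of $\sigma$ and of $\chi$ over this type therefore differ by $O(n|\log\eps|)$. There are $n^2+O(n)$ flags of this type. Insert this in \eqref{seq} and sum over the labels.
\end{proof}

\section{Concentration around the coplanar states}\label{S4}

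In this section we prove Theorem \ref{T2}. Proposition \ref{P:vol} controls configurations in which coplanarity fails with positive density. To control a single edge we need a chessboard estimate for the triangular tiling, which we prove first.

We use one consequence of the DLR equations. For $\mu\in\cG_\beta$, the law of the spins in $\Lambda_n$ satisfies
\begin{equation}\label{dlr}
 \exp(-C\beta n)\le\frac{\mu(E)}{Z_{\Lambda_n}(\beta;E)/Z_{\Lambda_n}(\beta)}\le\exp(C\beta n)
\end{equation}
for every event $E$ of positive measure that depends only on these spins.

Fix an integer $b\ge1$ and call the triangles of the tiling $b\TT$ \emph{blocks}. An event $E$ depending on the spins in $\Delta_b$ is \emph{symmetric} if it is invariant under the six symmetries of $\Delta_b$. It then has a well defined copy $E_B$ on every block $B$. Set
\[
 \cP(E)=\liminf_{k\to\infty}\frac1{2k^2}\log Z_{\Lambda_{kb}}\Bigl(\beta;\bigcap_{B\subset\Lambda_{kb}}E_B\Bigr).
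\]

\begin{prop}\label{P:chess}
For every symmetric event $E$, every block $B$ and every $\mu\in\cG_\beta$,
\[
 \mu(E_B)\le4\exp\Bigl(\cP(E)-\tfrac32b^2\psi(\beta)\Bigr).
\]
\end{prop}

\begin{proof}
Fix $\tau\in(0,1)$ and give each block two possible weights,
\[
 W_0(B)=\exp(-\beta H_B),\qquad W_1(B)=(\mathbf 1_{E_B}+\tau)\exp(-\beta H_B).
\]
A \emph{pattern} $\omega$ assigns $0$ or $1$ to each block. Let $Z(\Lambda,\omega)$ be the integral of $\prod_{B\subset\Lambda}W_{\omega(B)}(B)$. The logarithms of the weights are bounded. Hence a periodic pattern has a pressure per block $\cP(\omega)$, which is the same for free and periodic boundary conditions. If $\Lambda_{kb}$ is a period cell of $\omega$, then
\begin{equation}\label{bdry}
 |\log Z(\Lambda_{kb},\omega)-2k^2\cP(\omega)|\le C'k .
\end{equation}
Here $C'$ may depend on $\beta,b,\tau$, but not on $\omega$ or $k$. Let $\cP_0=\frac32b^2\psi(\beta)$ and $\cP_1$ be the pressures of the two constant patterns. We first show that
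\begin{equation}\label{pat}
 \cP(\omega)\le(1-r)\cP_0+r\cP_1
\end{equation}
for every periodic pattern in which $1$ has frequency $r$.

\emph{Step 1: reflection in one direction.} Each of the three families of lines of $b\TT$ cuts the plane into strips. Fix one family. For a strip $\Sigma$, let $\omega^\Sigma$ be the pattern obtained from $\omega|_\Sigma$ by repeated reflection in the lines of the family. It is periodic. We claim that $\cP(\omega)$ is at most the average of $\cP(\omega^\Sigma)$ over the strips in one period.

Wrap the plane onto a cylinder along the direction of the strips, with a circumference compatible with the period. Integrating out the spins inside $\Sigma$ gives a bounded integral kernel $K_\Sigma$ between the $L^2$ spaces of the spins on its two boundary circles. The partition function of $m$ consecutive strips is
\[
 \langle1,K_{\Sigma_1}\cdots K_{\Sigma_m}1\rangle\le\prod_{i=1}^m\|K_{\Sigma_i}\|.
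\]
The adjoint $K_\Sigma^*$ is the kernel of the mirror image of $\Sigma$. So $\|K_\Sigma\|^{2m}\le\operatorname{Tr}(K_\Sigma K_\Sigma^*)^m$, and the trace is the partition function of $\omega^\Sigma$ on a torus. Letting $m$ and the circumference tend to infinity proves the claim. The average frequency of $1$ is unchanged by this operation.

\emph{Step 2: iteration.} Choose linear coordinates with $y_1+y_2+y_3=0$ in which the lines of $b\TT$ are $\{y_i\in\ZZ\}$. A block is described by the integer parts $(j_1,j_2,j_3)$ of its interior points, and $j_1+j_2+j_3\in\{-1,-2\}$. At its centre $y_1-y_2=j_1-j_2$.

The integer $j_1-j_2$ enumerates the blocks of a strip $\{j_3=\text{const}\}$, and it is preserved by the reflections in the lines $\{y_3\in\ZZ\}$. After Step 1 for this family, every pattern therefore has the form $a(j_1-j_2)$ with a periodic sequence $a$.

Apply Step 1 to such a pattern, now with the strips $\{j_1=\text{const}\}$. Their blocks are enumerated by $i=j_2-j_3$, and $j_2=\lfloor(i-j_1-1)/2\rfloor$. The new patterns are $a'(j_2-j_3)$, where
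\[
 a'(i)=a\bigl(j_1-\lfloor(i-j_1-1)/2\rfloor\bigr)
\]
and $j_1$ is the index of the chosen strip. Thus $a'$ is a reversed shift of $a$ in which every letter is written twice.

Continue cyclically through the three families. After $m$ doublings, $\cP(\omega)$ is bounded by an average of pressures $\cP(\omega')$, where each $\omega'$ is given by a sequence whose constant runs have length at least $2^m$. Tile the plane by translates of $\Lambda_{kb}$. The pattern $\omega'$ is constant on all but a fraction $Ck2^{-m}$ of them. Decoupling the tiles and using \eqref{bdry} for the constant patterns gives
\[
 \cP(\omega')\le(1-r')\cP_0+r'\cP_1+C'(k^{-1}+k2^{-m}),
\]
where $r'$ is the frequency of $1$ in $\omega'$. The average of $r'$ is $r$. Letting $m\to\infty$ and then $k\to\infty$ proves \eqref{pat}.

\emph{Step 3: passage to $\mu$.} Any pattern on $\Lambda_{kb}$ extends periodically. By \eqref{bdry} and \eqref{pat},
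\[
 \log Z(\Lambda_{kb},\omega)\le C'k+\sum_{B\subset\Lambda_{kb}}\cP_{\omega(B)} .
\]
We have $\exp(\mathbf 1_{E_B})\le1+2(\mathbf 1_{E_B}+\tau)$. Expand the product of these bounds as a sum over patterns. Jensen's inequality and \eqref{dlr} then yield
\[
 \sum_{B\subset\Lambda_{kb}}\mu(E_B)\le\log\mu\Bigl(\exp\sum_{B\subset\Lambda_{kb}}\mathbf 1_{E_B}\Bigr)
 \le C'k+2k^2\log\bigl(1+2\exp(\cP_1-\cP_0)\bigr).
\]
The rhombus contains $k^2$ translates of any given block. Hence $\mu(E_B)\le4\exp(\cP_1-\cP_0)$.

Finally, arrange copies of $\Lambda_{kb}$ periodically, separated by corridors one block wide. The copies share no spins, and the weights in the corridors are at most $2$. So
\[
 \cP_1\le\frac{\log Z(\Lambda_{kb},1)}{2(k+1)^2}+\frac Ck
\]
with an absolute constant $C$. Letting $\tau\downarrow0$ and then $k\to\infty$ gives $\limsup_{\tau\downarrow0}\cP_1\le\cP(E)$.
\end{proof}

\begin{cor}\label{C:fin}
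For every symmetric event $E$ on $\Delta_\ell$ and every $\mu\in\cG_\beta$,
\[
 \mu(E)\le4\exp\bigl(-\tfrac32(\ell+3)^2\psi(\beta)\bigr)\,Z_{\Delta_\ell}(\beta;E).
\]
\end{cor}

\begin{proof}
Take $b=\ell+3$ and impose $E$ on the concentric triangle of side $\ell$ inside each block. These triangles share no spins. Since all other terms of the energy are nonnegative, $\cP(E)\le\log Z_{\Delta_\ell}(\beta;E)$.
\end{proof}

We can now compare the volume estimate with the lower bound on the pressure. For the rest of the paper
\[
 \eps=\beta^{-1/2}\log\beta .
\]

\begin{prop}\label{P:loc}
Let $0<\eta<\frac14$ and $\kappa=\beta^{-1/4+\eta/2}$. For $\beta\ge\beta_0(\eta)$, $\mu\in\cG_\beta$, every triangle $t$ and every edge $e$,
\[
 \mu(|L_t|>\eps)\le\exp\bigl(-\tfrac13\log^2\beta\bigr),\qquad\mu(D_e>\kappa)\le\beta^{-\eta/32}.
\]
\end{prop}

\begin{proof}
For $b=1$ and $E=\{|L_t|>\eps\}$ we have $\cP(E)\le-\frac12\log^2\beta$. Propositions \ref{P:low} and \ref{P:chess} give the first bound.

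Now take $b=2$. A block has four triangles and three interior edges. Let $E$ be the event that $|L_t|\le\eps$ on all four triangles and $D_e>\kappa$ on at least one interior edge. This event is symmetric. For even $n$ the rhombus $\Lambda_n$ contains $n^2/2$ blocks. If $E$ occurs on all of them, the configuration lies in the set $X_n$ of Proposition \ref{P:vol} with $G=\frac12(\log_2(\kappa/\sqrt\eps)-1)$. Therefore
\[
 \exp\cP(E)\le C\eps^{11}|\log\eps|^{12}(\kappa/\sqrt\eps)^{-1/15}.
\]
By Proposition \ref{P:low}, $\exp(-6\psi(\beta))\le C\beta^{11/2}$. Proposition \ref{P:chess} now gives
\[
 \mu(E)\le C(\log\beta)^{24}\beta^{-\eta/30}.
\]
Every edge is an interior edge of a lattice translate of $\Delta_2$. Adding the probability that $|L_t|>\eps$ on one of its four triangles completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Upper bound.} Put $\rho=\beta^{-1/4+\eta}$ and let $\cU$ be the union of all rotations of $U_\ell(\rho/2)$. By Proposition \ref{P:loc}, outside an event of probability $C\ell^2\beta^{-\eta/32}$ we have $|L_t|\le\eps$ and $D_e\le\kappa$ throughout $\Delta_\ell$. In that case Lemma \ref{L:rig} provides a rotation and a colouring with
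\[
 |z_e|\le C\ell\kappa=o(\rho),\qquad|\varphi_e|\le C\ell^3\kappa^2=o(\rho^2).
\]
Also $\eps=o(\rho^2)$. So for large $\beta$,
\begin{equation}\label{inU}
 \mu(\cU)\ge1-C\beta^{-9\eta/800}.
\end{equation}
On $\cU$ we have $\dist(S,M_\ell)\le\rho$.

\emph{Lower bound.} Put $r=\beta^{-1/4-\eta}$, so that $r^2\le\eps\le r$ for large $\beta$. Fix an integer $k$, to be chosen in terms of $\eta$, and let $N=\frac32k(k+1)$. Let $E$ be the symmetric event that $\dist(S,M_k)\le r$ and $|L_t|\le\eps$ on $\Delta_k$.

The rotation group is covered by $C\eps^{-3}$ balls of radius $\eps$. By Lemma \ref{L:rig}(ii), $E$ is therefore covered by $C\eps^{-3}$ rotations of the set on which, for some colouring,
\[
 \|\varphi\|_\infty\le Ck\eps,\qquad\|z\|_\infty\le Cr,\qquad\|Az\|_\infty\le\eps .
\]
By Lemma \ref{L:lin}, the component of $z$ orthogonal to the kernel of $A$ is $O(k^3\eps)$ on this set. Hence
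\[
 Z_{\Delta_k}(\beta;E)\le C_k\,\eps^{-3}\,\eps^{N+k^2}\,r^{N-k^2}
 \le C_k\,\beta^{\,2-\frac{11}8k^2-\frac\eta2k^2}.
\]
Corollary \ref{C:fin} and Proposition \ref{P:low} give $\mu(E)\le C_k\beta^{Ck-\eta k^2/2}$. Choose $k$ so that this exponent is at most $-2$. Together with the first bound of Proposition \ref{P:loc}, this shows that $\mu(\dist(S,M_k)\le r)\le1/\beta$ for large $\beta$.

For large $\beta$ we have $\ell\ge k$, and so $\dist(S,M_\ell)\ge\dist(S,M_k)$. The theorem follows from \eqref{inU}, since $9/800>1/100$.
\end{proof}

\section{Conclusion}\label{S5}

It remains to prove Theorem \ref{T1}. By \eqref{inU}, the pressure can be computed from the tube on a triangle of size $\beta^\gamma$. On this tube Lemma \ref{L:scal} compares different temperatures. Set
\[
 F(\beta)=\psi(\beta)+\tfrac{11}{12}\log\beta,\qquad\gamma=\tfrac1{2500}.
\]

\begin{prop}\label{P:F}
For large $\beta$ and $\beta/2\le\beta'\le2\beta$ we have $|F(\beta')-F(\beta)|\le C\beta^{-\gamma}\log\beta$.
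\end{prop}

\begin{proof}
Take $\eta=1/25$, so that $\ell=\lceil\beta^\gamma\rceil$ and $\rho=\beta^{-21/100}$ in the proof of Theorem \ref{T2}. The event $\cU$ is symmetric. By \eqref{inU} it has probability at least $\frac12$ under any $\mu\in\cG_\beta$. Corollary \ref{C:fin} and the bound $|\psi(\beta)|\le C\log\beta$ give
\[
 \log Z_{\Delta_\ell}(\beta;\cU)\ge\tfrac32\ell^2\psi(\beta)-C\ell\log\beta .
\]
A rotation by an angle at most $c\rho^2$ maps $U_\ell(\rho/2)$ into $U_\ell(\rho)$. So $\cU$ is covered by $C\rho^{-6}$ rotations of $U_\ell(\rho)$. By rotation invariance, the same lower bound holds for $\log Z_{\Delta_\ell}(\beta;U_\ell(\rho))$, with a larger $C$.

For large $\beta$ we have $\ell^3\rho\le1$ and $\beta\ell^5\rho^5=\ell^5\beta^{-1/20}\le1$. Lemma \ref{L:glue} at $\beta'$, followed by Lemma \ref{L:scal}, yields
\[
 \tfrac32\ell^2\psi(\beta')\ge\tfrac32\ell^2\psi(\beta)+\tfrac{11}8\ell^2\log\frac\beta{\beta'}-C\ell\log\beta .
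\]
Dividing by $\frac32\ell^2$ gives $F(\beta')\ge F(\beta)-C\ell^{-1}\log\beta$. The reverse inequality follows by exchanging $\beta$ and $\beta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The errors in Proposition \ref{P:F} are summable along $\beta,2\beta,4\beta,\dots$. Hence $F$ has a finite limit $s_*$, and $F(\beta)=s_*+O(\beta^{-\gamma}\log\beta)$. This is the first assertion.

Let $\mu\in\cG_\beta$. By \eqref{dlr} and Jensen's inequality,
\[
 \log\frac{Z_{\Lambda_n}(\beta')}{Z_{\Lambda_n}(\beta)}\ge-(\beta'-\beta)\,\mu(H_{\Lambda_n})-C\beta n .
\]
Thus $\psi(\beta')\ge\psi(\beta)-(\beta'-\beta)u(\mu)$ for all $\beta'>0$. Take $\beta'=(1\pm h)\beta$ with $0<h\le\frac12$. Proposition \ref{P:F} gives
\[
 \Bigl|\beta u(\mu)-\frac{11}{12}\Bigr|\le Ch+\frac{C\beta^{-\gamma}\log\beta}{h}.
\]
With $h=\beta^{-\gamma/2}$, both assertions hold for $c_*=1/6000$.
\end{proof}

\begin{thebibliography}{VBCC80}

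\bibitem[BCK04]{BCK04} Biskup, M.; Chayes, L.; Kivelson, S. A. Order by disorder, without order, in a two-dimensional spin system with $O(2)$ symmetry. \emph{Ann. Henri Poincar\'e} 5 (2004), 1181--1205.

\bibitem[BCN05]{BCN05} Biskup, M.; Chayes, L.; Nussinov, Z. Orbital ordering in transition-metal compounds: I. The 120-degree model. \emph{Comm. Math. Phys.} 255 (2005), 253--292.

\bibitem[BK06]{BK06} Biskup, M.; Koteck\'y, R. Forbidden gap argument for phase transitions proved by means of chessboard estimates. \emph{Comm. Math. Phys.} 264 (2006), 631--656.

\bibitem[CHS92]{CHS92} Chalker, J. T.; Holdsworth, P. C. W.; Shender, E. F. Hidden order in a frustrated system: properties of the Heisenberg kagom\'e antiferromagnet. \emph{Phys. Rev. Lett.} 68 (1992), 855--858.

\bibitem[CM13]{CM13} Chern, G.-W.; Moessner, R. Dipolar order by disorder in the classical Heisenberg antiferromagnet on the kagome lattice. \emph{Phys. Rev. Lett.} 110 (2013), 077201.

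\bibitem[FILS78]{FILS78} Fr\"ohlich, J.; Israel, R.; Lieb, E. H.; Simon, B. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62 (1978), 1--34.

\bibitem[FL78]{FL78} Fr\"ohlich, J.; Lieb, E. H. Phase transitions in anisotropic lattice spin systems. \emph{Comm. Math. Phys.} 60 (1978), 233--267.

\bibitem[HP22]{HP22} Hadas, D.; Peled, R. Columnar order in random packings of $2\times2$ squares on the square lattice. Preprint, 2022.

\bibitem[HR92]{HR92} Huse, D. A.; Rutenberg, A. D. Classical antiferromagnets on the kagom\'e lattice. \emph{Phys. Rev. B} 45 (1992), 7536--7539.

\bibitem[MC98]{MC98} Moessner, R.; Chalker, J. T. Low-temperature properties of classical geometrically frustrated antiferromagnets. \emph{Phys. Rev. B} 58 (1998), 12049--12062.

\bibitem[OWW14]{OWW14} Otto, F.; Weber, H.; Westdickenberg, M. G. Invariant measure of the stochastic Allen--Cahn equation: the regime of small noise and large system size. \emph{Electron. J. Probab.} 19 (2014), no. 23.

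\bibitem[RB93]{RB93} Reimers, J. N.; Berlinsky, A. J. Order by disorder in the classical Heisenberg kagom\'e antiferromagnet. \emph{Phys. Rev. B} 48 (1993), 9539--9554.

\bibitem[SCHB93]{SCHB93} Shender, E. F.; Cherepanov, V. B.; Holdsworth, P. C. W.; Berlinsky, A. J. Kagom\'e antiferromagnet with defects: satisfaction, frustration, and spin folding in a random spin system. \emph{Phys. Rev. Lett.} 70 (1993), 3812--3815.

\bibitem[SSS25]{SSS25} Seong, K.; Shen, H.; Sosoe, P. Concentration and fluctuations of sine-Gordon measure around topological multi-soliton manifold. arXiv:2512.23957.

\bibitem[VBCC80]{VBCC80} Villain, J.; Bidaux, R.; Carton, J.-P.; Conte, R. Order as an effect of disorder. \emph{J. Physique} 41 (1980), 1263--1272.

\bibitem[We10]{We10} Weber, H. Sharp interface limit for invariant measures of a stochastic Allen--Cahn equation. \emph{Comm. Pure Appl. Math.} 63 (2010), 1071--1109; arXiv:0908.2717.

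\bibitem[Zh08]{Zh08} Zhitomirsky, M. E. Octupolar ordering of classical kagome antiferromagnets in two and three dimensions. \emph{Phys. Rev. B} 78 (2008), 094423.

\end{thebibliography}
\end{document}
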